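\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjx}{Conjecture}
\renewcommand{\theconjx}{\Alph{conjx}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sech}{\operatorname{sech}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Robin Laplacian --- audible angles]{The Robin Laplacian --- polygonal drums, audible angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
One can hear the angles of a polygon that carries a Robin boundary condition. For each fixed nonzero Robin parameter, positive or negative, we prove that the spectrum determines every interior angle, with multiplicity. No convexity or genericity is assumed, holes are allowed, and finitely many eigenvalues may be discarded.

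Hence the number of vertices is audible, and so is convexity. Triangles, rectangles and regular polygons are spectrally determined among all polygons, and at most six polygons share the spectrum of a given quadrilateral.

For a polytope in $\R^n$, the spectra at $n-1$ nonzero parameters determine each dihedral angle and the total measure of the ridges on which it occurs. In particular, polyhedra in $\R^3$ that are isospectral at two nonzero parameters are scissors congruent.
\end{abstract}

\maketitle

\section{\bf Introduction}

How much of a polygon $\Omega$ can be recovered from the eigenvalues of the Robin problem
\[
-\Delta u=\lambda u \quad\text{in $\Omega$,}\qquad
\frac{\partial u}{\partial \mathbf n}+\alpha u=0\quad\text{on $\partial\Omega$?}
\]
In the Neumann and Dirichlet cases ($\alpha=0$ and $\alpha=\infty$), Gordon, Webb and Wolpert \cite{GWW} found noncongruent polygons with the same spectrum. Positive results are scarce, partly because the heat trace expansion of a polygon stops after three terms \cite{BS}. These give the area, the perimeter, and the single number $\sum_i(\pi^2-\theta_i^2)/\theta_i$ formed from the angles. The three terms do determine a triangle among triangles, as Grieser and Maronna \cite{GM} showed after an earlier wave trace proof by Durso \cite{Du}. Parallelograms, trapezoids and regular polygons are also determined within suitable classes \cite{LR15,HLR,EG}, and the presence of corners is audible \cite{LR16}. But we know of no proof that the Dirichlet or Neumann spectrum reveals even the number of vertices.

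Arendt, ter Elst and Kennedy \cite{AEK} showed that the transplantation behind the Gordon--Webb--Wolpert example does not carry over to Robin conditions, and suggested that Robin drums might be easier to hear. Laugesen \cite[Section 3]{La} confirmed this for rectangles: when $\alpha\neq0$, two eigenvalues distinguish a rectangle from all other rectangles. We obtain a result that applies to every polygon. A nonzero Robin parameter makes all the angles audible.

\subsection*{Overview of results}
For one fixed $\alpha\neq0$, the Robin spectrum of a polygon determines:
\begin{itemize}
\item all interior angles, with multiplicity (Theorem \ref{angles}),
\item the number of vertices, the number of holes, and whether the polygon is convex (Corollary \ref{counts}),
\item the polygon itself, if it is a triangle, rectangle or regular polygon, and the polygon up to six possibilities if it is a quadrilateral (Corollary \ref{shapes}).
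\end{itemize}
In $n$ dimensions, the spectra at $n-1$ nonzero parameters determine:
\begin{itemize}
\item the dihedral angles, with the measures of their ridges (Theorem \ref{ridges}),
\item the scissors congruence class, when $n=3$ or $4$ (Corollary \ref{dehn}),
\item almost every simplex, among simplices (Corollary \ref{simplices}).
\end{itemize}

The mechanism can be seen at a right angle. Separation of variables shows that such a corner contributes
\[
\Big(\tfrac12e^{s^2}\operatorname{erfc}(s)-\tfrac14\Big)^{2},\qquad s=\alpha\sqrt t,
\]
to the heat trace. As $t\to0$ we hear only the Taylor series at $s=0$. That series converges, though, and so it knows the behavior as $s\to-\infty$, whatever the sign of the actual parameter. The growth rate $e^{2s^2}$ there is the signature of a right angle.

A convex corner of angle $\theta$ can be recognized in the same way, from the ground state energy $-\alpha^2/\sin^2(\theta/2)$ of an attractive Robin wedge. That energy is known from Levitin and Parnovski \cite{LP}; see also \cite{KP}. A reflex corner has no bound state. To recognize it, we continue a Fredholm determinant onto a second sheet and locate its real zeros there exactly. This step uses the difference equation method that Malyuzhinets \cite{Ma} devised for diffraction by an impedance wedge.

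The closest earlier work on the Robin heat trace is by Nursultanov, Rowlett and Sher \cite{NRS}, who computed it for curvilinear polygons through the constant term. At that order the corners contribute just as in the Neumann case. For the Steklov problem, Krymski, Levitin, Parnovski, Polterovich and Sher \cite{KLPPS} recover side lengths and, up to an explicit ambiguity, angles of generic curvilinear polygons by a different method.

Results are stated in Section \ref{results}. Sections \ref{heat} and \ref{wedge} develop the heat trace and the wedge determinant, and Section \ref{proofs} completes the proofs.

\section{\bf Hearing polygons and polytopes}\label{results}

A \textbf{polytope} in $\R^n$, $n\geq2$, is a bounded connected Lipschitz open set whose closure is a finite union of $n$-simplices. When $n=2$ we call it a \textbf{polygon}. It need not be convex or simply connected. Its interior angles lie in $(0,2\pi)$, and points with angle $\pi$ are not counted as vertices.

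Two polytopes \textbf{sound alike at $\alpha$} if their Robin eigenvalue sequences for the parameter $\alpha$, counted with multiplicity, coincide after finitely many terms are deleted from each. Isospectral polytopes certainly sound alike.

\subsection*{Angles}

\begin{theorem}[Hearing the angles of a Robin polygon]\label{angles}
Fix a real number $\alpha\neq0$. Two polygons that sound alike at $\alpha$ have the same area, the same perimeter, and the same interior angles counted with multiplicity.
\end{theorem}

The area and perimeter are classical invariants. The angles are the new content.

\begin{corollary}[Hearing vertices, holes and convexity]\label{counts}
Polygons that sound alike at some $\alpha\neq0$ have the same number of vertices and the same number of holes. If one is convex then so is the other.
\end{corollary}

\subsection*{Shapes}
In the next result the competitor $\Omega'$ is an arbitrary polygon, with any number of sides.

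\begin{corollary}[Hearing special polygons]\label{shapes}
Suppose polygons $\Omega$ and $\Omega'$ sound alike at some $\alpha\neq0$.

(i) If $\Omega$ is a triangle, a rectangle or a regular polygon, then $\Omega'$ is congruent to $\Omega$.

(ii) If $\Omega$ is a convex polygon circumscribed about a circle, then $\Omega'$ is circumscribed about a circle of the same radius, and can differ from $\Omega$ only in the cyclic order of its angles.

(iii) If $\Omega$ is a quadrilateral, convex or not, then $\Omega'$ lies in one of at most six congruence classes determined by $\Omega$.
\end{corollary}

\subsection*{Higher dimensions}
Write $W_\theta=\{re^{i\phi}:r>0,\ 0<\phi<\theta\}$ for the planar wedge of angle $\theta\in(0,2\pi)$. For $\theta\neq\pi$, let $\omega_\Omega(\theta)$ be the $(n-2)$-dimensional measure of the set of boundary points at which the tangent cone of $\Omega$ is congruent to $W_\theta\times\R^{n-2}$. This function vanishes for all but finitely many $\theta$. For a polygon it counts the vertices of angle $\theta$, and for a polyhedron in $\R^3$ it is the total length of the edges with dihedral angle $\theta$.

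\begin{theorem}[Hearing dihedral angles and ridges]\label{ridges}
If polytopes $\Omega,\Omega'\subset\R^n$ sound alike at $n-1$ distinct nonzero values of $\alpha$, then they have the same volume and surface area, and $\omega_\Omega=\omega_{\Omega'}$.
\end{theorem}

Theorem \ref{angles} is the case $n=2$.

Isospectral domains built by transplantation are assembled from congruent pieces. The next result is a converse of sorts. Recall that two polytopes are scissors congruent if one can be cut into finitely many polyhedral pieces that reassemble, by rigid motions, into the other.

\begin{corollary}[Hearing the scissors congruence class]\label{dehn}
Polytopes in $\R^3$ that sound alike at two nonzero parameters are scissors congruent. So are polytopes in $\R^4$ that sound alike at three nonzero parameters.
\end{corollary}

\begin{corollary}[Hearing simplices]\label{simplices}
Let $n\geq3$ and fix $n-1$ distinct nonzero parameters. Up to congruence, only finitely many simplices sound like a given simplex in $\R^n$ at all these parameters. For almost every choice of its vertices, the given simplex is the only one.
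\end{corollary}

\subsection*{Open problems}
Our method does not recover the individual side lengths of a polygon or the cyclic order of its angles. By Proposition \ref{expansion}, these affect only exponentially small terms in the heat trace. So the following remains unproved, even for quadrilaterals.

\begin{conjx}[Hearing a convex Robin polygon]
For each $\alpha\neq0$, a convex polygon is determined up to congruence by its Robin spectrum.
\end{conjx}

We also do not know whether a single parameter suffices in Theorem \ref{ridges} when $n\geq3$. Finally, the proofs use infinitely many eigenvalues, and so they do not address the question in \cite{La} of hearing a triangle from its first three.

\section{\bf The heat trace of a polytope}\label{heat}

Let $D$ be a polytope or one of its tangent cones. Each such cone is either $\R^n$ or the region above a Lipschitz graph. The Neumann heat kernel $p_t(x,y)$ of $D$ is continuous up to the boundary and satisfies the standard Gaussian bound (see \cite{BH})
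\[
0\leq p_t(x,y)\leq CN_t(x-y),\qquad N_t(x)=t^{-n/2}e^{-c|x|^2/t},\qquad 0<t\leq1 .
\]
Define $p^{(0)}=p$ and
\[
p^{(j)}_t(x,y)=\int_0^t\!\!\int_{\partial D}p_s(x,z)\,p^{(j-1)}_{t-s}(z,y)\,dS(z)\,ds,\qquad j\geq1 .
\]
On a cone with vertex at the origin,
\begin{equation}\label{scaling}
p^{(j)}_t(x,y)=t^{(j-n)/2}\,p^{(j)}_1(x/\sqrt t,y/\sqrt t),
\end{equation}
so that on cones the estimates below hold for all $t>0$.

\begin{lemma}[Size and locality]\label{local}
Let $0<t\leq1$.

(i) $p^{(j)}_t(x,y)\leq C^{j+1}t^{j/2}N_t(x-y)$.

(ii) If two such domains agree in the ball $B(x,\rho)$, then their values of $p_t^{(j)}(x,x)$ differ by at most $C_jt^{(j-n)/2}e^{-c_j\rho^2/t}$.
\end{lemma}

\begin{proof}
(i) We have $N_s(x-z)N_{t-s}(z-y)=N_t(x-y)N_\sigma(z-z_0)$, where $\sigma=s(t-s)/t$ and $z_0$ does not depend on $z$. Since $\int_{\partial D}N_\sigma(z-z_0)\,dS\leq C\sigma^{-1/2}$ and $\int_0^t\sigma^{-1/2}\,ds=\pi\sqrt t$, the claim follows by induction.

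(ii) By (i) we may assume $\rho^2\geq t$. Let $y,z\in B(x,\rho/2)$ and $s\leq t$. The two domains have the same heat kernel for reflected Brownian motion killed on leaving $B(x,3\rho/4)$. By the strong Markov property, each Neumann kernel exceeds this killed kernel at $(s,y,z)$ by a nonnegative amount that is at most
\[
\sup\{p_{s'}(w,z):s'\leq s,\ |w-x|=3\rho/4\}\leq Cs^{-n/2}e^{-c'\rho^2/s}.
\]
After decreasing the constant in $N$, the difference of the two Neumann kernels is therefore bounded by $Ce^{-c''\rho^2/t}N_s(y-z)$.

Now $p_t^{(j)}(x,x)$ is an integral of a product of $j+1$ kernels along chains of points that start and end at $x$. For chains staying in $B(x,\rho/2)$, change the kernels from one domain to the other, one at a time. Any other chain has a step of length at least $\rho/(2j+2)$, and the kernel for that step obeys a bound of the same form. In each case we gain a factor $e^{-c_j\rho^2/t}$, and the remaining Gaussians are integrated as in (i).
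\end{proof}

The Robin heat semigroup is an entire function of $\alpha$, since its quadratic form is affine in $\alpha$ with an infinitesimally form bounded perturbation. Duhamel's formula identifies its Taylor coefficients as the operators with kernels $(-1)^jp_t^{(j)}$. Thus by Lemma \ref{local}(i), for small $t$,
\begin{equation}\label{dyson}
\sum_ke^{-t\lambda_k(\Omega;\alpha)}=\sum_{j=0}^\infty(-\alpha)^jT_j(t),\qquad T_j(t)=\int_\Omega p_t^{(j)}(x,x)\,dx ,
\end{equation}
and the terms with $j\geq J$ contribute $O(t^{(J-n)/2})$.

To describe the corner contributions, let $G_\theta$ be the Neumann Green function of $-\Delta+1$ on the planar wedge $W_\theta$. Let $S_\theta$ be the operator on $L^2(\partial W_\theta)$ with kernel $G_\theta$. We identify all the boundaries $\partial W_\theta$ with $\R$ by signed arclength from the vertex. For $j\geq2$ the kernel of $S_\theta^j$ is continuous, because $z\mapsto G_\theta(z,\cdot)$ is continuous into $L^2(\R)$. Put
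\begin{equation}\label{sj}
s_j(\theta)=\int_\R\big(S_\theta^j(z,z)-S_\pi^j(z,z)\big)\,dz,\qquad j\geq2 .
\end{equation}
The next proof shows that this integral converges absolutely.

\begin{proposition}[Heat coefficients]\label{expansion}
For each polytope $\Omega\subset\R^n$ there are numbers $a_{j,k}$ such that
\begin{equation}\label{poly}
T_j(t)=\sum_{k=0}^na_{j,k}\,t^{(j-k)/2}+O(e^{-c_j/t})\qquad\text{as $t\to0$.}
\end{equation}
If $j\geq1$ then $a_{j,n}=0$. If $j\geq2$ then $a_{j,n-1}$ is $|\partial\Omega|$ times a constant depending only on $j$ and $n$, and
\begin{equation}\label{ridgecoeff}
a_{j,n-2}=\frac{(4\pi)^{1-n/2}}{j\,\Gamma(j/2)}\sum_\theta\omega_\Omega(\theta)\,s_j(\theta).
\end{equation}
\end{proposition}

\begin{proof}
Step 1. Triangulate a large cube containing $\overline\Omega$ in its interior, so that $\overline\Omega$ is a subcomplex. Consider an $n$-simplex in $\overline\Omega$ of the barycentric subdivision. Its vertices $b_0,\dots,b_n$ are the barycenters of a flag of faces $F_0\subset\dots\subset F_n$, and its points are
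\[
x=b_0+\sum_{i=1}^ny_i(b_i-b_{i-1}),\qquad 1=y_0>y_1>\dots>y_n>0 .
\]
Let $K_k$ be the tangent cone of $\Omega$ at $b_k$, with its vertex placed at $b_k$. It is invariant under translations parallel to $F_k$, and it agrees with $\Omega$ on the open star of $F_k$. The barycentric coordinate of $x$ at each vertex of $F_k$ is at least $y_k/(n+1)$. Hence that star contains the ball $B(x,cy_k)$.

Write $q_k(t,x)$ for the value of $p_t^{(j)}(x,x)$ in the cone $K_k$. By translation invariance and \eqref{scaling},
\[
q_k=t^{(j-n)/2}Q_k(Y_{k+1},\dots,Y_n),\qquad Y_i=y_i/\sqrt t ,
\]
for some function $Q_k$. Lemma \ref{local}(ii) shows that $q_0$ is within $O(e^{-c/t})$ of the corresponding value in $\Omega$, and that
\[
|Q_k-Q_{k+1}|\leq Ce^{-cY_{k+1}^2}.
\]
Decompose $q_0=q_n+\sum_{k<n}(q_k-q_{k+1})$. Since $K_n=\R^n$, the term $q_n$ equals $(4\pi t)^{-n/2}$ when $j=0$ and vanishes when $j\geq1$. In the $k$th term of the sum, integrating over $y_1,\dots,y_k$ gives a factor $(1-\sqrt t\,Y_{k+1})^k/k!$. The remaining integral can be extended to all $Y_{k+1}>\dots>Y_n>0$ with exponentially small error. The result is $t^{(j-k)/2}$ times a polynomial in $\sqrt t$ of degree at most $k$. Summing over the simplices proves \eqref{poly} and the claim about $a_{j,n}$.

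\smallskip
Step 2. Let $j\geq2$. Integrating out $x$ in \eqref{dyson} by the semigroup property leaves a closed chain of $j$ boundary points, weighted by one of its $j$ time increments. These increments sum to $t$, so cyclic symmetry gives
\[
T_j(t)=\frac tj\int_{\partial\Omega}p_t^{(j-1)}(z,z)\,dS(z).
\]
For $z\in\partial W_\theta=\R$, write $P_\theta(z)$ for the value of $p_1^{(j-1)}(z,z)$ in the planar wedge. Then $P_\pi$ is constant and $P_\theta(z)-P_\pi=O(e^{-cz^2})$ by Lemma \ref{local}(ii). Let $\gamma_j(\theta)=\int_\R(P_\theta-P_\pi)\,dz$.

Put $\delta=t^{1/3}$. The boundary points within distance $\delta$ of the $(n-3)$-skeleton have measure $O(\delta^2)=o(\sqrt t)$; there are none when $n=2$. About every other boundary point, $\Omega$ agrees on a ball of radius $c\delta$ with a half-space or a copy of $W_\theta\times\R^{n-2}$. The kernels on such a product are those of the wedge times the free heat kernel of $\R^{n-2}$. So Lemma \ref{local} and \eqref{scaling} give
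\[
T_j(t)=\frac{(4\pi)^{1-n/2}}{j}\,t^{(j+1-n)/2}\Big(P_\pi|\partial\Omega|+\sqrt t\sum_\theta\omega_\Omega(\theta)\gamma_j(\theta)+o(\sqrt t)\Big).
\]
Finally, on the planar wedge,
\[
S_\theta^j(z,z)=\int_0^\infty e^{-t}p_t^{(j-1)}(z,z)\,dt=\int_0^\infty e^{-t}t^{(j-3)/2}P_\theta(z/\sqrt t)\,dt .
\]
Subtracting the case $\theta=\pi$ and integrating in $z$ yields $s_j(\theta)=\Gamma(j/2)\gamma_j(\theta)$, which proves \eqref{ridgecoeff}.
\end{proof}

\section{\bf The determinant of a wedge}\label{wedge}

The goal of this section is to show that the sequences $\big(s_j(\theta)\big)_j$ for different angles are linearly independent. We use three classical integrals \cite{GR}, valid for real $\tau,\nu$ and for $0<\zeta<\pi$, $|\eta|<\pi/2$:
\begin{align}
\int_\R\frac{\sinh\zeta\nu}{\sinh\pi\nu}\,e^{i\nu\tau}\,d\nu&=\frac{\sin\zeta}{\cosh\tau+\cos\zeta},\label{I1}\\
\int_\R\frac{\cosh\eta\nu}{\cosh(\pi\nu/2)}\,e^{i\nu\tau}\,d\nu&=\frac{2\cos\eta\cosh\tau}{\sinh^2\tau+\cos^2\eta},\label{I2}\\
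\int_0^\infty K_{i\nu}(r)\cos(r\sinh\tau)\,dr&=\frac{\pi\cos\nu\tau}{2\cosh\tau\cosh(\pi\nu/2)} .\label{I3}
\end{align}
Here $K_{i\nu}$ is the modified Bessel function.

Let $H$ be the space of even functions in $L^2(\R,d\nu)$, and let $B$ be convolution with $\tfrac12\sech(\pi\nu/2)$. By \eqref{I2}, $B$ is the Fourier multiplier $\sech\tau$, so that $0\leq B\leq1$. Define
\[
w_\theta^+=\coth\frac{\theta\nu}2,\qquad w_\theta^-=\tanh\frac{\theta\nu}2,\qquad
m_\theta^\pm=w^\pm_\theta\tanh\frac{\pi\nu}2,\qquad M_\theta^\pm=B^{1/2}m_\theta^\pm B^{1/2}.
\]
The functions $m_\theta^\pm$ are even, bounded and nonnegative, and tend exponentially to $1$ at infinity.

\begin{lemma}[Reduction to the line]\label{reduction}
A unitary map that does not depend on $\theta$ carries $S_\theta$ to $M_\theta^+\oplus M_\theta^-$ on $H\oplus H$. Each operator $M_\theta^\pm-B$ is of trace class.
\end{lemma}

\begin{proof}
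Splitting into even and odd functions of $z$ gives $S_\theta=S^+\oplus S^-$, with both parts acting on $L^2(0,\infty)$. In the variables $(\log r,\phi)$, the form $\int(|\nabla u|^2+u^2)$ on $W_\theta$ is that of $\mathcal L-\partial_\phi^2$, where $\mathcal L=-(r\partial_r)^2+r^2$. The Kontorovich--Lebedev transform \cite{Le} diagonalizes $\mathcal L$ on $L^2(dr/r)$, with eigenfunctions $K_{i\nu}$, eigenvalues $\nu^2$ and Plancherel measure $2\pi^{-2}\nu\sinh\pi\nu\,d\nu$. The Neumann Green function $G$ of $-\partial_\phi^2+\nu^2$ on $(0,\theta)$ satisfies
\[
G(0,0)\pm G(0,\theta)=\frac{\cosh\theta\nu\pm1}{\nu\sinh\theta\nu}=\frac{w_\theta^\pm(\nu)}{\nu}.
\]
Hence for $f\in C_c^\infty(0,\infty)$,
\[
\langle f,S^\pm f\rangle=\frac2{\pi^2}\int_0^\infty w_\theta^\pm(\nu)\sinh\pi\nu\,\Big|\int_0^\infty fK_{i\nu}\,dr\Big|^2d\nu .
\]
The map $Uf(\tau)=(\pi^{-1}\cosh\tau)^{1/2}\int_0^\infty f(r)\cos(r\sinh\tau)\,dr$ is unitary onto the even functions in $L^2(\R,d\tau)$. Let $\widetilde f\in H$ be the unitary Fourier transform of $Uf$. Parseval's identity and \eqref{I3} give
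\[
\int_0^\infty fK_{i\nu}\,dr=\frac{\pi\,(B^{1/2}\widetilde f)(\nu)}{\sqrt2\cosh(\pi\nu/2)} .
\]
Therefore $\langle f,S^\pm f\rangle=\int_\R m_\theta^\pm|B^{1/2}\widetilde f|^2\,d\nu$, as claimed. The trace class property holds because $|m_\theta^\pm-1|^{1/2}B^{1/2}$ is Hilbert--Schmidt.
\end{proof}

For $\mu\in\C\setminus(-\infty,-1]$, define the analytic functions
\[
d_\theta^\pm(\mu)=\det\big[(1+\mu M_\theta^\pm)(1+\mu B)^{-1}\big],
\qquad\text{and put}\qquad
\Phi_\theta=\frac{d_\theta^+d_\theta^-}{d_\pi^+d_\pi^-}.
\]
The operator $S_\theta^j-S_\pi^j$ is of trace class. For $j\geq2$ it has a continuous kernel, and so its trace is the integral \eqref{sj}. Setting $s_1(\theta)=\Tr(S_\theta-S_\pi)$, we obtain for small $\mu$ that
\begin{equation}\label{generating}
\log\Phi_\theta(\mu)=\sum_{j=1}^\infty\frac{(-1)^{j-1}}j\,s_j(\theta)\,\mu^j .
\end{equation}

\subsection*{Convex corners}

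\begin{lemma}[Zeros on the first sheet]\label{firstsheet}\

(i) If $\pi\leq\theta<2\pi$ then $d_\theta^\pm(\mu)\neq0$ for all $\mu>-1$.

(ii) If $0<\theta<\pi$ then $\Phi_\theta(\mu)\neq0$ for $\mu>-\sin(\theta/2)$, and $\Phi_\theta(-\sin(\theta/2))=0$.
\end{lemma}

\begin{proof}
The determinant $d_\theta^\pm(\mu)$ vanishes exactly when $-1/\mu$ is an eigenvalue of the nonnegative operator $M_\theta^\pm$. We have $m_\theta^-\leq1$ for every $\theta$, and $m_\theta^+\leq1$ when $\theta\geq\pi$. The corresponding operators have norm at most $1$, which proves (i).

Let $\theta<\pi$, $m=m_\theta^+$ and $\psi=\sinh(\theta\nu/2)/\sinh(\pi\nu/2)\in H$. Then $m\psi=\cosh(\theta\nu/2)/\cosh(\pi\nu/2)$. By \eqref{I1} and \eqref{I2}, the Fourier transforms of $\psi$ and $m\psi$ are
\[
\frac{\sin\theta}{\sinh^2\tau+\cos^2(\theta/2)}\qquad\text{and}\qquad\frac{2\cos(\theta/2)\cosh\tau}{\sinh^2\tau+\cos^2(\theta/2)} .
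\]
Hence $B(m\psi)=\psi/\sin(\theta/2)$. Thus $m^{1/2}Bm^{1/2}$, which has a positive symmetric kernel, has the positive eigenfunction $m^{1/2}\psi$. By Schur's test, the eigenvalue $1/\sin(\theta/2)$ equals the norm. This operator has the same nonzero spectrum and eigenvalues as $M_\theta^+$, and (ii) follows.
\end{proof}

\subsection*{Reflex corners}
For $\theta\geq\pi$ we need growing solutions of the eigenvalue equation.

\begin{lemma}[Explicit solutions]\label{explicit}
Let $\pi\leq\theta<2\pi$ and $0<\eta<\pi/2$, and put $A=\cos\eta$. For each choice of sign there is a continuous even function $\psi$ with
\[
\psi=A\,B(m_\theta^\pm\psi),\qquad \psi(\nu)=ae^{\eta\nu}+be^{-\eta\nu}+o(e^{-\eta\nu})\quad\text{as $\nu\to+\infty$,}
\]
and $a\neq0$. For the minus sign, $b\neq0$. For the plus sign, $b=0$ if and only if $\eta=(\theta-\pi)/2$.
\end{lemma}

\begin{proof}
Step 1. On the strip $0\leq\Im\tau\leq\theta$ define the function of Malyuzhinets type
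\[
E(\tau)=\exp\int_0^\infty k(\nu)\big[\cos\nu(\tau-i\theta/2)-1\big]\,d\nu,\qquad k(\nu)=\frac{\cosh\eta\nu}{\nu\cosh(\pi\nu/2)\sinh(\theta\nu/2)} .
\]
It is analytic and nonzero on a slightly wider strip, and $E(i\theta-\tau)=E(\tau)$. For $\tau=x+i(\theta/2+y)$ with $|y|\leq\theta/2$,
\[
\log|E(\tau)|=O(1)-\int_0^\infty k(\nu)\cosh\nu y\,(1-\cos\nu x)\,d\nu=-\frac{\pi|x|}\theta+O(1),
\]
because $k(\nu)\cosh\nu y-2/(\theta\nu^2)$ is bounded in $L^1(0,\infty)$. Hence both
\[
g^-(\tau)=E(\tau)\qquad\text{and}\qquad g^+(\tau)=E(\tau)\cosh(\pi\tau/\theta)
\]
are bounded on the strip. For real $\tau$, integrating \eqref{I2} gives
\[
\log E(\tau+i\theta)-\log E(\tau)=-2i\int_0^\infty\frac{\cosh\eta\nu\,\sin\nu\tau}{\nu\cosh(\pi\nu/2)}\,d\nu=-2i\arctan\frac{\sinh\tau}A .
\]
Writing $g=g^\pm$ and $\rho=(\sinh\tau+iA)/(\sinh\tau-iA)$, we conclude that
\begin{equation}\label{functional}
g(\tau+i\theta)=\pm\rho(\tau)g(\tau),\qquad g(-\tau)=-\rho(\tau)g(\tau),\qquad\tau\in\R .
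\end{equation}

Step 2. Put
\[
h(\tau)=\frac{g(\tau)}{\sinh\tau-iA},\qquad\chi(\nu)=\int_\R h(\tau)e^{i\nu\tau}\,d\tau,\qquad\psi(\nu)=\cosh(\pi\nu/2)\,\chi(\nu).
\]
The function $h$ is even by \eqref{functional} and is $O(e^{-|\Re\tau|})$ at infinity. So $\chi$ is smooth and even. The only possible poles of $h$ in $0<\Im\tau<\pi$ are at $i(\pi/2\mp\eta)$. Shifting the contour to a line with $\pi/2+\eta<\Im\tau<\pi$ shows that $\chi$ decays exponentially and that $\psi$ has the stated asymptotic form, with
\[
a=\frac{\pi i}{\sin\eta}\,g\big(i(\pi/2-\eta)\big),\qquad b=-\frac{\pi i}{\sin\eta}\,g\big(i(\pi/2+\eta)\big).
\]
On the segment from $0$ to $i\pi$, the function $g^-$ has no zeros and $g^+$ vanishes only at $i\theta/2$. Since $\pi/2-\eta<\theta/2$, the claims about $a$ and $b$ follow.

\smallskip
Step 3. It remains to verify the equation. Let $X$ and $\widehat g$ be the distributional Fourier transforms of the bounded functions $h\sinh\tau$ and $g$, normalized as for $\chi$. We have
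\[
(\sinh\tau-iA)h=g,\qquad(\sinh\tau+iA)h=\pm g(\tau+i\theta).
\]
Testing against compactly supported functions of $\nu$ and shifting the contour gives $X-iA\chi=\widehat g$ and $X+iA\chi=\pm e^{\theta\nu}\widehat g$. Eliminating $\widehat g$, we find
\[
X=iA\,w_\theta^\pm\chi .
\]
For the plus sign this is a principal value at $\nu=0$, and no delta mass occurs because $X$ is odd.

Let $Y=A\,B(m_\theta^\pm\psi)/\cosh(\pi\nu/2)$. The subtraction formula for $\tanh$ gives
\[
Y(\nu)=\frac1{2i}\int_\R\Big[\tanh\frac{\pi\nu}2-\tanh\frac{\pi(\nu-\nu')}2\Big]X(\nu')\,d\nu' .
\]
The bracket is bounded by $\pi|\nu'|/2$, and so $Y(\nu)\to0$ as $\nu\to\infty$ by dominated convergence. The first term in the bracket has zero principal value integral, since $X$ is odd. Differentiating the second term yields
\[
Y'=\frac{i\pi}4\,\sech^2(\pi\nu/2)*X .
\]
Convolution with $\sech^2(\pi\nu/2)$ is the Fourier multiplier $4\tau/(\pi\sinh\tau)$. Thus $Y'$ is the transform of $i\tau h$, which is $\chi'$. Both $Y$ and $\chi$ vanish at infinity, and so $Y=\chi$. This is the required equation.
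\end{proof}

The substitution $\mu=\cos\zeta$ maps the strip $0<\Re\zeta<\pi$ into the domain of $d_\theta^\pm$. We now cross the edge of that strip. Write
\[
\Sigma=\{\zeta:0<\Re\zeta<3\pi/2,\ \zeta\neq\pi\}.
\]

\begin{lemma}[Zeros on the second sheet]\label{secondsheet}
Let $\pi\leq\theta<2\pi$. The functions $d_\theta^\pm(\cos\zeta)$ continue analytically from $0<\Re\zeta<\pi$ to $\Sigma$. On the interval $\pi<\zeta<3\pi/2$, the continuation of $d_\theta^-$ has no zeros, and that of $d_\theta^+$ vanishes exactly when $\zeta=(\pi+\theta)/2$.
\end{lemma}

\begin{proof}
Write $m_\theta^\pm=1-v^2$ with $v\geq0$. Because $\theta\geq\pi$, we have $v\leq Ce^{-\pi|\nu|/2}$. Cyclicity of the determinant gives
\[
d_\theta^\pm(\cos\zeta)=\det(1-\cos\zeta\;vR_\zeta v),\qquad R_\zeta=B(1+\cos\zeta\,B)^{-1}.
\]
The operator $R_\zeta$ is the multiplier $(\cosh\tau+\cos\zeta)^{-1}$. By \eqref{I1}, it is convolution with
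\[
r_\zeta(\nu)=\frac{\sinh\zeta\nu}{\sin\zeta\,\sinh\pi\nu}.
\]
Identify $H$ with $L^2(0,\infty)$. The kernel $v(\nu)[r_\zeta(\nu-\nu')+r_\zeta(\nu+\nu')]v(\nu')$ is continuous in $(\nu,\nu')$ and analytic in $\zeta\in\Sigma$. Locally uniformly in $\zeta$, it is bounded by $Ce^{-\varepsilon(\nu+\nu')}$ for some $\varepsilon>0$. By Hadamard's inequality, Fredholm's series for the determinant then defines an analytic function $d(\zeta)$ on $\Sigma$. This is the continuation.

Fix $0<\eta<\pi/2$. Put $A=\cos\eta$, $R=R_{\pi-\eta}$ and $e(\nu)=\cosh\eta\nu$. Then $\cos(\pi\pm\eta)=-A$ and
\[
r_{\pi+\eta}=r_{\pi-\eta}-\frac{2e}{\sin\eta}.
\]
On even functions, convolution with $e$ is the rank one map $f\mapsto e\int_\R ef$. Since $R\geq0$, the operator $1+AvRv$ is invertible and $d(\pi-\eta)\neq0$. The formula for a rank one perturbation gives
\begin{equation}\label{rankone}
\frac{d(\pi+\eta)}{d(\pi-\eta)}=1-\frac{2A}{\sin\eta}\int_\R ve\,(1+AvRv)^{-1}(ve)\,d\nu .
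\end{equation}

Take $\psi$ from Lemma \ref{explicit}. It satisfies $(1-AB)\psi=-AB(v^2\psi)$. Also $(1-AB)e=0$ by \eqref{I2} at $\tau=0$. Both $\psi-2ae$ and $v^2\psi$ lie in $H$, where $1-AB$ is invertible. Therefore
\begin{equation}\label{LS}
\psi-2ae=-AR(v^2\psi).
\end{equation}
Multiplying by $v$ shows that $v\psi=2a(1+AvRv)^{-1}(ve)$.

Next multiply \eqref{LS} by $e^{\eta\nu}$ and let $\nu\to+\infty$. The quantity $e^{\eta\nu}r_{\pi-\eta}(\nu-\nu')$ is bounded by $Ce^{\eta\nu'}$ and tends to $e^{\eta\nu'}/\sin\eta$. Since $v^2\psi=O(e^{(\eta-\pi)|\nu'|})$ and $2\eta<\pi$, dominated convergence gives
\[
b-a=-\frac A{\sin\eta}\int_\R e\,v^2\psi\,d\nu .
\]
Hence the right side of \eqref{rankone} equals $b/a$, and Lemma \ref{explicit} locates its zeros.
\end{proof}

\subsection*{Independence}

\begin{proposition}[Corner coefficients are linearly independent]\label{independence}
Let $\theta_1<\dots<\theta_N$ lie in $(0,2\pi)\setminus\{\pi\}$, and let $c_1,\dots,c_N$ be real numbers. Suppose $\sum_ic_is_j(\theta_i)=0$ for all sufficiently large even $j$, or for all sufficiently large odd $j$. Then every $c_i$ is zero.
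\end{proposition}

\begin{proof}
If not, then after discarding terms we may assume $c_1\neq0$. By \eqref{generating} there are a sign $\epsilon=\pm1$ and a polynomial $Q$ such that
\[
\sum_ic_i\big[\log\Phi_{\theta_i}(\mu)+\epsilon\log\Phi_{\theta_i}(-\mu)\big]=Q(\mu)
\]
for small $\mu$. Substituting $\mu=\cos\zeta$ and differentiating gives, for $\zeta$ near $\pi/2$,
\begin{equation}\label{identity}
\sum_ic_i\frac d{d\zeta}\log\Phi_{\theta_i}(\cos\zeta)+\epsilon\sum_ic_i\frac d{d\zeta}\log\Phi_{\theta_i}(-\cos\zeta)=\frac d{d\zeta}Q(\cos\zeta).
\end{equation}
Let $\zeta_1=(\pi+\theta_1)/2$, so that $\cos\zeta_1=-\sin(\theta_1/2)$. The second sum is meromorphic on $\Sigma$, where $-\cos\zeta$ avoids $(-\infty,-1]$. It is regular at $\zeta_1$ by Lemma \ref{firstsheet}, because $-\cos\zeta_1>0$. The right side is entire.

Suppose $\theta_1<\pi$. Then \eqref{identity} extends as an identity of meromorphic functions to $0<\Re\zeta<\pi$, which contains $\zeta_1$. By Lemma \ref{firstsheet}, $\Phi_{\theta_1}(\cos\zeta)$ vanishes at $\zeta_1$, while the other $\Phi_{\theta_i}(\cos\zeta)$ are finite and nonzero there.

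Suppose instead $\theta_1>\pi$. Then all the angles are reflex, and \eqref{identity} extends to the connected set $\Sigma$ by Lemma \ref{secondsheet}. That lemma shows that the continuations of $d_\pi^\pm$ are nonzero at $\zeta_1\in(\pi,3\pi/2)$. It also shows that, among the continuations of the $d_{\theta_i}^\pm$, only that of $d_{\theta_1}^+$ vanishes there.

In either case the first sum in \eqref{identity} has a pole at $\zeta_1$, with residue a positive integer multiple of $c_1$. This is a contradiction.
\end{proof}

\section{\bf Proofs of main theorems}\label{proofs}

\begin{proof}[\bf Proof of Theorems \ref{angles} and \ref{ridges}]
By \eqref{dyson} and Proposition \ref{expansion}, the heat trace of $\Omega$ has a complete asymptotic expansion as $t\to0$, in which the coefficient of $t^{\ell/2}$ is
\[
\sum_{\substack{0\leq k\leq n\\ \ell+k\geq0}}(-\alpha)^{\ell+k}a_{\ell+k,k},\qquad\ell\geq-n .
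\]
Denote the numbers belonging to $\Omega'$ by $a'_{j,k}$. If the polytopes sound alike at $\alpha$, then their heat traces differ by a finite sum of terms $\pm e^{-\lambda t}$, which is a power series in $t$. So the coefficients of $t^{\ell/2}$ agree whenever $\ell$ is negative or odd.

Since $a_{1,n}=0$, the coefficients with $\ell=-n$ and $\ell=1-n$ are those of the Neumann heat trace. They are $(4\pi)^{-n/2}|\Omega|$ and $\frac14(4\pi)^{(1-n)/2}|\partial\Omega|$; see \cite{Br}. Thus the volumes and surface areas agree.

Now let $\ell\geq3$ be odd. The terms with $k=n$ vanish, and those with $k=n-1$ agree for the two polytopes because the surface areas agree. Dividing by $(-\alpha)^\ell\neq0$ leaves
\[
\sum_{k=0}^{n-2}(-\alpha)^k\big(a_{\ell+k,k}-a'_{\ell+k,k}\big)=0 .
\]
This polynomial in $\alpha$ has degree at most $n-2$ and vanishes at $n-1$ points, so it is identically zero. Its top coefficient, together with \eqref{ridgecoeff}, gives
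\[
\sum_\theta\big(\omega_\Omega(\theta)-\omega_{\Omega'}(\theta)\big)\,s_{\ell+n-2}(\theta)=0\qquad\text{for all odd $\ell\geq3$.}
\]
Proposition \ref{independence} now implies $\omega_\Omega=\omega_{\Omega'}$. When $n=2$ only one parameter was needed, and $\omega_\Omega$ counts the vertices of each angle.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{counts}]
The angles determine the number of vertices. A polygon with $H$ holes satisfies $\sum_i(\pi-\theta_i)=2\pi(1-H)$, and a polygon is convex exactly when it has no reflex angle.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{shapes}]
Write $\mathcal A$ for area and $L$ for perimeter.

(ii) Lhuilier's inequality \cite{FT} says that a convex polygon satisfies $L^2\geq4\mathcal A\sum_i\cot(\theta_i/2)$, with equality exactly when it is circumscribed about a circle. The polygon $\Omega'$ is convex, and each side of the inequality is the same for $\Omega'$ as for $\Omega$. Hence $\Omega'$ is circumscribed about a circle, of radius $2\mathcal A/L$. Such a polygon is determined by the radius and the cyclic sequence of its angles.

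(i) For triangles and regular polygons this follows from (ii), since the angles have only one cyclic order up to reversal. If $\Omega$ is a rectangle then so is $\Omega'$, and the sides are determined by $\mathcal A$ and $L$.

(iii) The polygon $\Omega'$ is a quadrilateral with the same angles as $\Omega$, in one of at most three cyclic orders up to reversal. Fix the order, and hence the directions of the sides. The side lengths $l_1,\dots,l_4$ then lie in a two-dimensional vector space, on which $L$ is a linear form and $\mathcal A$ is a quadratic form.

This quadratic form is nondegenerate. For a parallelogram it is a nonzero multiple of $l_1l_2$. Otherwise we may assume sides $2$ and $4$ are not parallel, so that $l_1,l_3$ are coordinates on the space. Computing signed areas from the point where the lines of sides $2$ and $4$ meet gives $\mathcal A=\kappa_1l_1^2+\kappa_3l_3^2$ with $\kappa_1\kappa_3\neq0$.

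Thus $\mathcal A$ is not a multiple of $L^2$, and so it is not constant on the line where $L$ takes the prescribed value. It takes the prescribed area at no more than two points of that line.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{dehn}]
The Dehn invariant of $\Omega$ is $\sum_\theta\omega_\Omega(\theta)\otimes\theta\in\R\otimes_{\mathbb Q}(\R/\pi\mathbb Q)$. By Theorem \ref{ridges}, the two polytopes have the same volume and Dehn invariant. These two conditions imply scissors congruence, by the theorems of Sydler \cite{Sy} in $\R^3$ and Jessen \cite{Je} in $\R^4$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{simplices}]
A simplex is determined up to congruence by its volume and the Gram matrix of its unit facet normals. That matrix has unit diagonal and off-diagonal entries $x_{ij}=-\cos\theta_{ij}$. By Theorem \ref{ridges}, the dihedral angles of a competitor belong to a known finite set. This proves finiteness.

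Let $P(x)$ be the determinant of the symmetric $(n+1)\times(n+1)$ matrix with unit diagonal and off-diagonal entries $x_{ij}$. The Gram matrices of simplices form a nonempty open subset of the real hypersurface $P=0$, and $\nabla P\neq0$ there because their cofactors are positive. The complex zero set of $P$ consists of the Gram matrices of $n+1$ vectors on the irreducible quadric $\{z\in\C^n:z\cdot z=1\}$, and so it is irreducible. Hence $P$ is an irreducible polynomial.

Almost every simplex has distinct dihedral angles. The entries of a competitor are then $\sigma x$, for some permutation $\sigma$ of the pairs $\{i,j\}$, and $P(\sigma x)=0$. Suppose that for a given $\sigma$ this equation holds on a set of simplices of positive measure. By analyticity it holds for all simplices, and so $P$ divides $P\circ\sigma$. The two polynomials have the same degree and constant term, so they are equal.

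The cubic terms of $P$ are $2x_{ij}x_{jk}x_{ki}$. Thus $\sigma$ preserves the triangles of the complete graph on $n+1$ vertices. It therefore preserves adjacency of edges, and takes the edges through one vertex to the edges through one vertex. Hence $\sigma$ comes from relabelling the facets, and the competitor is congruent to the given simplex. There are only finitely many $\sigma$, so this conclusion holds outside a set of measure zero.
\end{proof}

\end{document}
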